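# Murmurations in every even degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove murmurations for automorphic forms of squarefree level on the definite orthogonal groups $SO(m)$, for every $m\ge2$ and every weight. The standard $L$-functions have degree $2\lfloor m/2\rfloor$. The results are unconditional and use no harmonic weights. We compute the murmuration function and show that, apart from explicit polar terms in some weights, it interpolates between the Katz–Sarnak values $0$ and $\pm\frac12$. The almost periodic dependence on the prime, found by Wang for $m=2$, occurs for every even $m$ and for no odd $m$.

## 1. Introduction

### 1.1 Previous results

Murmurations were discovered by He, Lee, Oliver and Pozdnyakov [HLOP]. In Sarnak's formulation [Sa], one averages $\varepsilon(f)a_f(p)\sqrt p$ over the members of a family with conductor of size $X$, and over primes in a short interval. The average should converge to a function of $\xi=p/X$. The Katz–Sarnak philosophy predicts that this function vanishes at $0$. At infinity it should tend to $\frac12$ for orthogonal symmetry and to $-\frac12$ for symplectic symmetry.

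Zubrilina [Zu] proved murmurations for holomorphic newforms of squarefree level; see also [NRWX]. Wang [Wa] proved them for class group characters of imaginary quadratic fields. Wang also found an almost periodic dependence on $p$, and asked whether it occurs in other families.

Further results, some assuming GRH, treat Dirichlet characters [LOP], the weight and eigenvalue aspects [BBLL, BLLSZ], the depth aspect [BKLMY, To], and prime power coefficients of newforms [HM]. Sawin and Sutherland [SS] treat elliptic curves, with primes replaced by integers without small prime factors. As far as I know, all families treated so far live on $GL_1$ or on a form of $GL_2$.

The families of Wang and Zubrilina are the cases $m=2$ and $m=3$ of a sequence of families, all of which we treat here.

### 1.2 The families

Fix $m\ge2$. Put $n=\lfloor m/2\rfloor$ and $\kappa=(m+1)/2$. Let $\iota=1$ for even $m$ and $\iota=2$ for odd $m$. A *lattice* $L$ is an even positive definite lattice of rank $m$, with Gram matrix $S$, quadratic form $Q(x)=\frac12x^TSx$ and dual $L^\#$. Its *discriminant* $N=\det S/\iota$ is an integer polynomial in the coefficients of $Q$.

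Let $N$ be squarefree and $V=L\otimes\mathbb Q$. The stabilizer $J$ of $L$ in $SO_V(\mathbb A_f)$ acts by $\pm1$ on each primary part of the cyclic group $L^\#/L$. The kernel $K$ of this action has index $2^{\omega(N)}$.

Fix a highest weight $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$, with representation $\rho_\lambda$ and character $\chi_\lambda$, and put $|\lambda|=\sum\lambda_j$. The automorphic forms of weight $\lambda$ are the functions
$$f:SO_V(\mathbb A_f)/K\to\rho_\lambda,\qquad f(\gamma g)=\gamma f(g)\quad(\gamma\in SO(V)).$$
For $p\nmid2N$, Kneser's $p$-neighbour operator acts on an eigenform by $p^{m/2-1}a_f(p)$. Here $a_f(p)$ is the $p$-th coefficient of the standard $L$-function, which has degree $2n$.

For even $m$ put $\varepsilon(f)=1$. For odd $m$, an element of $J$ acting as $-1$ on $L^\#/L$ defines the Atkin–Lehner involution. We let $\varepsilon(f)$ be $(-1)^{|\lambda|}$ times its eigenvalue.

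Let $\sum_f^{(N)}$ denote $2^{-\omega(N)-1}$ times the sum over all genera of discriminant $N$ and over an eigenbasis for each genus. The factor compensates for the number of genera. Put $d_N=\sum_f^{(N)}1$, and set
$$d_N^{\rm new}=d_N\quad(m\text{ even}),\qquad d_N^{\rm new}=\sum_{e\mid N}\mu(e)d_{N/e}\quad(m\text{ odd}).$$
Fix a nonzero smooth $\Phi\ge0$ with compact support in $(0,\infty)$, and let $\tilde\Phi$ be its Mellin transform. With $N$ running over squarefree integers, define
$$G(p,X)=\frac{\sum_{p\nmid N}\Phi(N/X)\sum_f^{(N)}\varepsilon(f)a_f(p)\sqrt p}{\sum_N\Phi(N/X)\,d_N^{\rm new}}.$$

For $m=2$ and $\lambda=0$ this is Wang's family. For $m=3$ it is Zubrilina's family of weight $2\lambda_1+2$. In both cases we keep the trivial representation when $\lambda=0$. For $m=5$ the forms correspond, apart from lifts, to Siegel paramodular forms with their spinor $L$-functions [DPRT].

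The following dictionary explains the definitions for odd $m$; the proofs do not use it. Consider a tempered local component at $\ell\mid N$, assumed generic if the group is split.

- If it is unramified, its $K_\ell$-fixed vectors form a plane on which the involution has trace zero. So oldforms cancel in the numerator, and Möbius inversion removes them from the denominator.
- Otherwise its conductor is $\ell$. The involution acts by the local root number in the split case [Ch], and by its negative in the nonsplit case.
- The number of nonsplit primes has the parity of $n(n+1)/2$, and the root number at infinity is $(-1)^{|\lambda|+n(n+1)/2}$. So $\varepsilon(f)$ is the global root number of such a newform.

### 1.3 Results

Let $u_p\in\hat{\mathbb Z}^\times$ have component $p$ at every $\ell\ne p$ and component $1$ at $p$.

**Theorem A.** *There are $\delta=\delta(m)>0$ and a continuous function $M_\Phi(\xi;u)$ on $(0,\infty)\times\hat{\mathbb Z}^\times$, given in (3.4), such that*
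$$\sum_{X^{1-\delta}\le p\le X^{1+\delta}}\big|G(p,X)-M_\Phi(p/X;u_p)\big|\ll X^{1-2\delta}.$$
*If $m$ is odd, $M_\Phi(\cdot\,;u)$ is independent of $u$. If $m$ is even, it depends only on $u$ modulo squares, and it changes whenever $u$ is multiplied by a nonsquare at a single odd prime.*

In particular, $G(p,X)=M_\Phi(p/X;u_p)+O(X^{-\delta})$ for all but $O(X^{1-\delta})$ of these primes.

For a prime $\ell$ we always write $q=1/\ell$. We use the notation $(x;q)_i=\prod_{a=0}^{i-1}(1-xq^a)$. Define
$$b_i(t)=\frac{(-1)^iq^{i^2}(t;q^2)_i}{(q^2;q^2)_i\,(qt;q^2)_i},\qquad E_\ell(t)=(qt;q^2)_n\Big((1+q)\sum_{i=0}^nb_i(t)-q^{2n+1}b_n(t)\Big).$$
When $\ell=2$ and $m$ is even, replace the large bracket by $\sum_{i\le n}b_i(t)$. Each $E_\ell$ is a polynomial. With $\mu_j=\lambda_j+m/2-j$, put
$$E(s)=\prod_\ell E_\ell(\ell^{m-2s}),\qquad \Gamma_\lambda(s)=\prod_{j=1}^n(2\pi)^{2s-1}\frac{\Gamma(1-s+\mu_j)}{\Gamma(s+\mu_j)},$$
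$$\mathcal M(s)=c\,\Gamma_\lambda(s)\,E(s)\prod_{j=1}^n\zeta(m+2-2j-2s).$$
We shall see that $\mathcal M$ is meromorphic in $\Re s>\frac14$, with a simple pole at $\frac12$. Let $c$ be the constant for which the residue there is $(-1)^{m+1}/2$.

**Theorem B.** *Let $X\to\infty$ with $P/X\to\xi>0$ and $X^{1-\delta}\le H=o(X)$. The mean of $G(p,X)$ over the primes in $[P,P+H]$ tends to*
$$M_\Phi(\xi)=\frac1{2\pi i}\int_{(3/4)}\mathcal I(s)\,ds+\sum_{j:\,\lambda_j=0}\operatorname*{Res}_{s=m/2+1-j}\mathcal I(s),$$
*where*
$$\mathcal I(s)=\mathcal M(s)\,\xi^{s-1/2}\,\frac{\tilde\Phi(\kappa+\frac12-s)}{\tilde\Phi(\kappa)}.$$

**Corollary C.** *As $\xi\to0$ we have $M_\Phi(\xi)\ll\xi^{1/2}$. If $\lambda_n\ge1$, then*
$$M_\Phi(\xi)=\frac{(-1)^{m+1}}2+O(\xi^{-1/4+\epsilon})\qquad(\xi\to\infty).$$
*If $\lambda_n=0$, the same holds after subtracting the residues in Theorem B.*

These results are new for every $m\ge4$. For $m=2,3$ the theorems of Wang and Zubrilina have explicit exponents and no exceptional set of this kind. I do not remove the exceptional set in general.

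Two constants in those papers provide checks on our formula.

- For $m=2$ and $\lambda=0$, $\operatorname{Res}_{s=1}\mathcal M$ is Wang's $11\pi/(12A)$, the contribution of the trivial character.
- For $m=3$, $-\operatorname{Res}_{s=1}\mathcal M=\frac{2\pi}{2\lambda_1+1}\prod_\ell\frac{\ell^3+\ell^2-1}{\ell(\ell^2+\ell-1)}$, which is Zubrilina's coefficient of $\sqrt\xi$.

The shape of $\mathcal M$ is the one suggested by Cowan's use of the ratios conjectures [Co].

### 1.4 Method

Wang and Zubrilina average class numbers of quadratic orders. In higher rank the trace formula involves CM orders of degree $2n$ and many singular classes, and we avoid evaluating these terms.

The trace counts lattices together with an isometry onto one of their own $p$-neighbours. Wall's parametrization turns such a pair into a non-symmetric matrix of prescribed determinant. Summing over $N$ leaves the determinant as the only equation, so equidistribution of Hecke points applies (§§2–5). The isometries with fixed vectors also contribute main terms. We show that these exactly cancel poles coming from the other isometries (§§6–8).

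## 2. Self-neighbours as bilinear forms

Let $O_k^*$ be the component of $O(k)$ with determinant $(-1)^k$, and let $d\gamma$ be its invariant probability measure. For $\gamma\in O_m^*$, let $\chi(\gamma)$ be the average of $(-1)^{|\lambda|}\chi_\lambda(-\gamma)$ over $O(m)$-conjugation. For $\gamma\in O(V)$ put
$$\operatorname{ht}(\gamma)=[L+(1-\gamma)L^\#:L].$$
If $p\nmid2N$, then $\operatorname{ht}(\gamma)=p$ exactly when $\gamma L$ is a $p$-neighbour of $L$ and $\gamma$ acts trivially on $L_\ell^\#/L_\ell$ for all $\ell\neq p$.

The Hecke operator attached to a $K$-bi-invariant compact set $\Omega$ has trace
$$\sum_x\frac1{|\Gamma_x|}\sum_{\gamma\in SO(V)}1_\Omega(x^{-1}\gamma x)\chi_\lambda(\gamma).$$
Here $x$ runs over $SO(V)\backslash SO_V(\mathbb A_f)/K$ and $\Gamma_x$ is its stabilizer. Our sets $\Omega$ are invariant under conjugation by $J$. Passing from $K$ to $J$ therefore gives a factor $2^{\omega(N)}$, and passing from proper classes to classes gives a factor $2$. Replacing $\gamma$ by $-\gamma$ when $m$ is odd, we obtain
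$$p^{m/2-1}\sum_f^{(N)}\varepsilon(f)a_f(p)=\sum_{[L]:\,N(L)=N}\frac1{|O(L)|}\sum_{\substack{\gamma\in O(V),\ \det\gamma=(-1)^m\\ \operatorname{ht}(\gamma)=p}}\chi(\gamma).\tag{2.1}$$
Likewise, $d_N$ is given by the same outer sum, with inner sum $\sum\chi_\lambda(\gamma)$ over $\gamma\in SO(V)$ of height $1$.

**Wall's theorem** [Ta, Ch. 11]. *Let $(V,Q)$ be a quadratic space over any field, with nondegenerate polar form. To $\gamma\in O(V)$ attach $V'=(1-\gamma)V$ and the form $B(x,(1-\gamma)v)=\langle x,v\rangle$ on $V'$. This is a bijection onto the pairs $(V',B)$ in which $B$ is a nondegenerate bilinear form on a subspace $V'$ and $B(x,x)=Q(x)$. The fixed space of $\gamma$ is $V'^\perp$. The sign $(-1)^{\dim V'}$ is a character, equal to $\det\gamma$ in characteristic other than $2$.*

In our situation put $k=\dim V'$, $h=m-k$ and $L'=L\cap V'$. In (2.1) we have $k\ge1$ and $h$ even. Extend a basis of $L'$ to a basis of $L$, and write
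$$S=\begin{pmatrix}S'&U\\U^T&S''\end{pmatrix},\qquad Y=S''-U^TS'^{-1}U.$$
Then $B$ is an arbitrary rational matrix with $B+B^T=S'$, and $\gamma|_{V'}=\gamma_B:=1-B^{-1}S'$.

Modulo $M_k(\mathbb Z)$, the matrix $B$ is congruent to a unique $A\in\operatorname{Alt}_k(\mathbb Q)/\operatorname{Alt}_k(\mathbb Z)$. Define the integer $y=y(A)$ by $y^2=[\mathbb Z^k+A\mathbb Z^k:\mathbb Z^k]$. Since $L^\#$ projects onto $L'^\#$, we have $(1-\gamma)L^\#=B^{-1}\mathbb Z^k$. Hence
$$\operatorname{ht}(\gamma)=y^2\det B.\tag{2.2}$$
Write $B=\frac12S'^{1/2}(1+\alpha)S'^{1/2}$ with $\alpha$ real and alternating. Then
$$\Delta:=\det(1-\gamma_B)=\frac{\det S'}{\det B}=\frac{2^k}{\det(1+\alpha)}\le2^k.\tag{2.3}$$

**Volumes.** Normalize Lebesgue measures so that the integral, the even symmetric and the integral alternating matrices have covolume one. Put
$$Z_k=\prod_{j=2}^k\zeta(j),\qquad o_k=\operatorname{vol}SO(k)=\prod_{j=2}^k\frac{2\pi^{j/2}}{\Gamma(j/2)},\qquad v_k=\frac{Z_k}{4o_k}.$$
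Minkowski's volume formula says that, on the orbifold of positive matrices modulo $GL_k(\mathbb Z)$, the determinant $D$ has distribution $v_kD^{(k-1)/2}dD$.

In Cayley coordinates, $o_k\,d\gamma=2^{\binom k2}\det(1+\alpha)^{1-k}d\alpha$. Also $dB=2^{-\binom k2}(\det S')^{(k-1)/2}dS'\,d\alpha$. So, for functions of $b=\det B$ and the conjugacy class of $\gamma_B$, the measure $dB$ modulo $GL_k(\mathbb Z)$ becomes
$$\tfrac14Z_k\,b^{k-1}\Delta\;db\,d\gamma.\tag{2.4}$$

## 3. The main term

Fix $\ell$. We say that $A\in\operatorname{Alt}_k(\mathbb Q_\ell)/\operatorname{Alt}_k(\mathbb Z_\ell)$ has *rank* $2r$ if it is $GL_k(\mathbb Z_\ell)$-equivalent to $A_1\oplus0$, where $A_1$ has size $2r$ and $A_1^{-1}\equiv0\pmod\ell$. Put $j=k-2r$, and let $\binom kj_\ell$ be the Gaussian binomial coefficient.

**Lemma 3.1.** *For $\Re w>0$ and $t=q^{2w}$,*
$$\sum_{\operatorname{rank}A=2r}y(A)^{2-2k-2w}=\binom kj_\ell q^{\binom k2-\binom j2}\phi_r(t),\qquad\phi_r(t)=t^r\frac{(q;q^2)_r}{(qt;q^2)_r}.$$

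*Proof.* Write the sum as an integral over $\operatorname{Alt}_k(\mathbb Q_\ell)$. The lattice $\{v\in\mathbb Z_\ell^k:Av\in\mathbb Z_\ell^k\}$ reduces modulo $\ell$ to one of the $\binom kj_\ell$ subspaces of dimension $j$. This subspace is spanned by the last $j$ basis vectors exactly when
$$A=\begin{pmatrix}A_1&A_1x\\x^TA_1&x^TA_1x+A_2\end{pmatrix},\qquad C:=A_1^{-1}\equiv0,\quad x\equiv0\pmod\ell,\quad A_2\text{ integral}.$$
Here $y=|\operatorname{Pf}C|_\ell^{-1}$ and $dA=|\operatorname{Pf}C|_\ell^{2-2k}dC\,dx\,dA_2$. Now use Igusa's integral [Ig, Ch. 10]:
$$\int_{\operatorname{Alt}_{2r}(\mathbb Z_\ell)}|\operatorname{Pf}|_\ell^{2w}=\frac{(q;q^2)_r}{(qt;q^2)_r}.\qquad\blacksquare$$

Given $A$, choose $B\in A+M_k(\mathbb Z_\ell)$, an integral $U$ and an even $S''$ according to Haar measure. Then $Q$ is a Haar random quadratic form on $\mathbb Z_\ell^m$, so $\mathbb P(\ell^2\mid N)\ll q^2$. For $y$ a power of $\ell$, consider the measure on $\mathbb Z_\ell^\times$ given by
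$$\Omega\mapsto\sum_{y(A)=y}\mathbb P\big(y^2\det B\in\Omega,\ \ell^2\nmid N\big).$$
Let $\nu_{k,\ell}(y;u)$ be its density with respect to additive Haar measure. By $GL_k(\mathbb Z_\ell)$-invariance, the density is constant on square classes. It is therefore at most $8$ times the total mass.

Put $D_{k,\ell}(w;u)=\sum_y\nu_{k,\ell}(y;u)y^{2-2k-2w}$. The term $y=1$ is $\prod_{i=2}^k(1-q^i)+O(q^2)$. So Lemma 3.1 gives
$$D_{k,\ell}(w;u)=1+O(q^2+q^{1+2\Re w})\qquad(\Re w\ge\epsilon).\tag{3.1}$$
If the condition $\ell^2\nmid N$ is replaced by $\ell^2\mid N$, the factor is $O(q^2)$.

For $u\in\hat{\mathbb Z}^\times$ and $\Re w>0$, define
$$D_k(w;u)=\prod_\ell D_{k,\ell}(w;u)=\sum_{y\ge1}\nu_k(y;u)y^{2-2k-2w},$$
$$I_k(w)=\int_{O_k^*}\Delta^w\chi(\gamma\oplus1_h)\,d\gamma,\qquad \mathcal Z_k(w;u)=\tfrac14Z_kD_k(w;u)I_k(w).$$
The isometries without fixed vectors will contribute
$$\begin{aligned}\tau_m(\xi;u)&=\frac{Z_m}4\sum_y\frac{\nu_m(y;u)}{y^{2m}}\int_{O_m^*}\Delta\,\chi(\gamma)\,\Phi\Big(\frac{\xi\Delta}{\iota y^2}\Big)d\gamma\\&=\frac1{2\pi i}\int_{(1)}\mathcal Z_m(w;u)\tilde\Phi(1-w)(\xi/\iota)^{w-1}dw.\end{aligned}\tag{3.2}$$
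For $1\le k<m$ with $h$ even, put
$$\tau_k(\xi;u)=v_h\,\mathcal Z_k(\tfrac{h+1}2;u)\,\tilde\Phi(\tfrac{h+1}2)\,(\xi/\iota)^{-(h+1)/2}.\tag{3.3}$$
Let $\beta=\prod_\ell\beta_\ell$, where $\beta_\ell=\mathbb P(\ell^2\nmid N)$ for even $m$, and $\beta_\ell=\mathbb P(\ell^2\nmid N)-q^\kappa\mathbb P(\ell\nmid N)$ for odd $m$. Finally, set
$$M_\Phi(\xi;u)=\frac{(\xi/\iota)^\kappa}{\dim\rho_\lambda\;v_m\,\beta\,\tilde\Phi(\kappa)}\sum_{\substack{1\le k\le m\\k\equiv m\ (2)}}\tau_k(\xi;u).\tag{3.4}$$
This function is continuous, by the uniform convergence in (3.1).

## 4. Tail estimates

The first lemma is in essence the convergence of a zeta function of symmetric matrices of the kind studied by Shintani and F. Sato.

**Lemma 4.1.** *Let $e$ be squarefree. Consider positive integral symmetric $m\times m$ matrices with leading principal minors $d_i\le D_i$ and $e^2\mid d_m$. The number of their classes under integral upper unitriangular substitutions is $O\big((D_1\cdots D_m)^{1+\epsilon}e^{-2+\epsilon}\big)$.*

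*Proof.* A symmetric matrix with nonzero leading minors is uniquely $g^T\operatorname{diag}(d_i/d_{i-1})g$ with $g$ unitriangular. The Jacobian of the coordinates $(d,g)$ is $1$. So the number $a_\ell(d)$ of $\ell$-adic classes with minors $d$ is the density at $d$ of the minors of a Haar random symmetric matrix.

By uniqueness of $g$, the global number of classes satisfies $a(d)\le\prod_\ell a_\ell(d)$. If $\ell\nmid d_1\cdots d_m$, then $a_\ell(d)=1$. In general $a_\ell(d)$ is unchanged when the $d_i$ are multiplied by unit squares, so
$$a_\ell(d)\le8^m|d_1\cdots d_m|_\ell^{-1}\;\mathbb P\big(|d_i(S)|_\ell=|d_i|_\ell\text{ for all }i\big).$$
Since $\mathbb P(\ell\mid d_i(S))\ll q$ and $\mathbb P(\ell^2\mid\det S)\ll q^2$, we get
$$\sum_{d:\ e^2\mid d_m}\frac{a(d)}{(d_1\cdots d_m)^{1+\epsilon}}\le\prod_{\ell\nmid e}\big(1+O(q^{1+\epsilon})\big)\prod_{\ell\mid e}O(q^2).\qquad\blacksquare$$

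Let $1\le z\le R$. Consider classes of triples $(L,L',B)$ with $k\ge1$, $\det S\le R$ and $y^2\det B\le R$. Call a positive matrix of size $i$ *skew* if its minimum on $\mathbb Z^i\setminus0$ is less than $\det^{1/i}/z$. Call a triple *bad* if $\det S'<R/z$, or if $S'$ or $Y$ is skew.

**Lemma 4.2.** *There are $O(R^{m+\epsilon}z^{-1/2})$ bad triples. For squarefree $e$, there are $O(R^{m+\epsilon}e^{-2})$ triples with $e^2\mid N$.*

*Proof.* Restrict to $\det S'\asymp D$. By (2.3), $D\ll R$.

Complete $L'\subset L$ to a full flag by repeatedly choosing a shortest vector and projecting, first in $L'$ and then in $L/L'$. Hermite's inequality gives
$$d_i\ll D^{i/k}\quad(i\le k),\qquad d_{k+i}\ll D(R/D)^{i/h}\quad(1\le i\le h).$$
By Lemma 4.1 there are $O(D^{m/2}R^{(h+1)/2+\epsilon})$ pairs $(L,L')$. Skewness improves the bound on $d_1$ or $d_{k+1}$, and so saves a factor $z$. The condition $e^2\mid N$ saves a factor $e^2$.

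Next fix $S'$ and $A$. The matrix $\alpha$ runs over a translate of $2\wedge^2L'^\#$. This lattice has covolume $\asymp D^{-(k-1)/2}$. It has a bounded fundamental domain, because $L'$ has minimum at least $1$.

Since $\|(1+\alpha)^{-1}\|\le1$, a bounded translation changes $\det(1+\alpha)$ by a bounded factor. Moreover $\det(1+\alpha)^{1-k}$ is integrable, being a multiple of the Haar density. Hence
$$\sum_\alpha\det(1+\alpha)^{1-k}\ll D^{(k-1)/2}.$$
Summing over $A$ with Lemma 3.1, the number of admissible $B$ above $S'$ is at most
$$\sum_B\Big(\frac R{y^2\det B}\Big)^{k-1+\epsilon}\ll R^{k-1+\epsilon}D^{-(k-1)/2}.$$
The product of the two counts is $R^{m+2\epsilon}(D/R)^{(h+1)/2}$. Sum over dyadic $D$. ∎

## 5. The asymptotic formula

In this section $\eta_0>0$ denotes a sufficiently small constant depending only on $m$.

### 5.1 Two equidistribution lemmas

The first lemma is the Linnik–Skubenko theorem with congruence conditions.

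**Lemma 5.1.** *Let $F$ be a function on $SL_k(\mathbb R)$ supported in $\|g\|\le T$, with supremum and Lipschitz constant at most $T$. Let $b\le T$, $p\nmid b$ and $\det C_0\equiv p\pmod b$. Then*
$$\sum_{\substack{C\in M_k(\mathbb Z),\ \det C=p\\C\equiv C_0\ (b)}}F(p^{-1/k}C)=\frac{p^{k-1}}{Z_k|SL_k(\mathbb Z/b)|}\int F(g)\,\delta(\det g-1)\,dg+O(T^{O(1)}p^{k-1-\eta_0}).$$

*Proof.* We may assume $k\ge2$. The matrices $C$ form a $\Gamma(b)$-bi-invariant set with $1+p+\dots+p^{k-1}$ cosets. Let $\mathcal T$ be the corresponding averaging operator on $L^2(\Gamma(b)\backslash SL_k(\mathbb R))$. Then $\mathcal T^*\mathcal T$ is a convex combination of the identity, with weight $O(1/p)$, and the spherical averaging operator at $p$ of type $\operatorname{diag}(p,1,\dots,1,p^{-1})$.

On functions of mean zero, the latter operator has norm $O(p^{-1/4})$ uniformly in $b$. This is the standard spectral gap [COU]. Strong approximation excludes $SL_k(\mathbb Q_p)$-fixed vectors. One then uses uniform decay of spherical matrix coefficients for $k\ge3$, and the Gelbart–Jacquet bound for $k=2$. Neither bound involves the level.

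Apply this to $f(g)=\sum_{\gamma\in\Gamma(b)}F(\gamma g)$, with mean $\bar f$. The function $\mathcal Tf$ has Lipschitz constant $T^{O(1)}$ for right translations. Averaging over a ball of radius $\varrho$ gives
$$|\mathcal Tf(1)-\bar f|\ll T^{O(1)}\big(\varrho+\varrho^{-O(1)}p^{-1/8}\big).$$
Optimize $\varrho$, and use that $SL_k(\mathbb Z)$ has covolume $Z_k$. ∎

The main term is the product of the real and $\ell$-adic densities of the equation $\det C=p$, with $p$ replaced by $1$ at the place $p$. Indeed,
$$\frac1{Z_k|SL_k(\mathbb Z/b)|}=b^{1-k^2}\prod_{\ell\nmid b}\prod_{i=2}^k(1-q^i).$$

**Lemma 5.2.** *Let $h\ge1$ and $e\le T$. Let $F$ be a function on symmetric $h\times h$ matrices, supported in $\|Y\|\le T$, with supremum and Lipschitz constant at most $T$. Then*
$$\sum_{U\bmod S'M_{k\times h}(\mathbb Z)}\ \sum_{S'':\ e^2\mid N}F(Y)=(\det S')^h\Big(\mathbb P(e^2\mid N\,;S')\int F+O\big(T^{O(1)}(\det S')^{-\eta_0}\big)\Big),$$
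*where the probability is over $U$ and the quadratic form of $S''$, both modulo $e^2$.*

*Proof.* Put $b=e^2$, and replace the sum over $U$ by a mean over a common period. Fix the class of $S''$, and write $U=U_0+bU_1$ with $U_0$ fixed. We must show that $U^TS'^{-1}U$ equidistributes modulo $b$ times the even symmetric matrices.

The characters of this torus are $\exp(\pi i\operatorname{tr}(\Theta\,\cdot)/b)$, with $\Theta$ integral and symmetric. For $\Theta\ne0$, Weyl differencing bounds the squared modulus of the mean of this character by
$$\mathbb P\big(bS'^{-1}U_1\Theta\text{ is integral}\big)\le\frac{(b\|\Theta\|)^k}{\det S'}.$$
The inequality follows by looking at one nonzero column of $\Theta$. Now approximate the periodization of $F$ by its Fejér means. ∎

### 5.2 The numerator

Take $z=X^\eta$ with $\eta$ small in terms of $m$ and $\eta_0$. Then take $\delta$ small in terms of $\eta$, and put $R=X^{1+\delta}$. Let $X^{1-\delta}\le p\le R$.

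Let $\mathcal S(p)$ be the right side of (2.1), summed against $\mu^2(N)\Phi(N/X)$ over all $N$, including multiples of $p$.

**Proposition 5.3.** *Uniformly for $|\Phi|\ll1$ supported in a fixed compact subset of $(0,\infty)$, with Lipschitz constant $O(z)$,*
$$\mathcal S(p)=p^{m-1}\sum_k\tau_k(p/X;u_p)+O\big(\mathcal B(p)+X^{m-1+O(\delta)}z^{-1/2}\big).$$
*Here $\mathcal B(p)\ge0$ is independent of $\Phi$, and $\sum_p\mathcal B(p)\ll X^{m+O(\delta)}z^{-1/2}$. The term $\tau_m$ is given by the first line of (3.2).*

*Proof.* Fix $k$. We are counting $(B,U,S'')$ modulo the stabilizer of $L'$ in $GL_m(\mathbb Z)$, with the usual automorphism weights.

*Truncation.* By reduction theory there are scale-invariant functions $\psi_i\ge0$ on positive $i\times i$ matrices with the following properties.

- The sum of $\psi_i$ over $GL_i(\mathbb Z)$ is at most $1$, and equals $1$ on matrices that are not skew.
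- On determinant one, the support and the Lipschitz constant of $\psi_i$ are bounded by $z^{O(1)}$.

Let $\theta$ increase smoothly from $0$ on $[0,\frac12]$ to $1$ on $[1,\infty)$. We replace our sum by
$$\sum_{e\le z}\mu(e)\sum_{y^2\det B=p}\psi_k(S')\,\theta\Big(\frac{z\det S'}R\Big)\chi(\gamma_B\oplus1_h)\sum_{U\bmod S'}\ \sum_{S'':\,e^2\mid N}\psi_h(Y)\,\Phi\Big(\frac{\det S'\det Y}{\iota X}\Big).$$
When $h=0$ the variables $U,S''$ are absent and $\psi_0=\det Y=1$. By Lemma 4.2 and the divisor bound, the error is $O(\mathcal B(p))$ with $\mathcal B$ as claimed.

*Equidistribution.* By (2.3), the remaining terms have $y^2\ll z$ and $\det(1+\alpha)\ll z$. So there are $z^{O(1)}$ classes $A$. The matrices $Y$, $Y^{-1}$ and $B/(\det B)^{1/k}$ have norm $z^{O(1)}$. If $h>0$, Lemma 5.2 evaluates the two inner sums.

For each $A$, choose a matrix $P_A$ with entries at most $y^2$ whose columns are a basis of $\{v\in\mathbb Z^k:Av\in\mathbb Z^k\}$. Then $C=BP_A$ is integral of determinant $p$. Both the condition $B\equiv A$ and the weight $\mathbb P(e^2\mid N;S')$ depend only on $C$ modulo $y^2e^2$. Apply Lemma 5.1 to each class. The real and $\ell$-adic Jacobians of $B\mapsto BP_A$ cancel by the product formula.

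The total error from the two lemmas is $O(z^{O(1)}X^{m-1-\eta_0})$, which is acceptable.

*The main term.* By Siegel's mean value theorem, skew matrices have relative volume $O(1/z)$. Removing $\psi_k$ and $\psi_h$ therefore changes the main term by a factor $1+O(1/z)$. Minkowski's formula shows that the integral over $Y$, including the factor $(\det S')^h$, is $\Psi(\det S')$, where
$$\Psi(D)=\begin{cases}v_hD^{(h-1)/2}(\iota X)^{(h+1)/2}\tilde\Phi(\frac{h+1}2),&h>0,\\ \Phi(D/\iota X),&h=0.\end{cases}$$
If we also remove $\theta$ and the restriction $e\le z$, then (2.4) gives
$$\frac{Z_k}4\,p^{k-1}\sum_y\frac{\nu_k(y;u_p)}{y^{2k}}\int_{O_k^*}\Delta\,\chi(\gamma\oplus1_h)\,\Psi(p\Delta/y^2)\,d\gamma=p^{m-1}\tau_k(p/X;u_p).$$

It remains to justify the last two removals. Apart from the local density, the summand is
$$\ll X^{m-1+O(\delta)}\,y^{2-2k}(\Delta/y^2)^{3/2}.$$
For $h=0$ this uses $\Delta/y^2\asymp X/p$. Where $\theta\ne1$ we have $\Delta/y^2\le X^{2\delta}/z$. So (3.1) with $w=\frac12$ shows that removing $\theta$ costs $X^{m-1+O(\delta)}/z$. By the remark after (3.1), the terms $e>z$ cost $X^{m-1+O(\delta)}\sum_{e>z}e^{-2+\epsilon}$. ∎

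We now remove the levels divisible by $p$. Apply the proposition with $\lambda=0$ and with a nonnegative weight that equals $1$ at the $O(X^\delta)$ relevant multiples of $p/X$ and vanishes at distance $1/z$ from them.

For this weight, (3.3) gives $\tau_k\ll X^{O(\delta)}/z$ when $k<m$. In $\tau_m$ we have $y\le X^{O(\delta)}$, and $\Delta$ is confined to $X^{O(\delta)}$ intervals of relative length $O(1/z)$. Fixing all eigenangles but one shows that each interval has Haar measure $O(z^{-1/2})$. Thus the levels divisible by $p$ contribute only to the error term.

### 5.3 The denominator

If $\gamma\ne1$ has height $1$, then $\det S'\le2^k$ by (2.3). So $L$ has a vector of bounded length, and $S$ is skew. By Lemma 4.1, skew lattices contribute $O(X^{\kappa+\epsilon}/z)$ to the denominator. The same bound holds for the terms $e>z$ of the squarefree sieve.

For the remaining terms, we count even symmetric matrices in congruence classes against the weight $\psi_m(S)\Phi(N/X)$. This is a Riemann sum with relative error $z^{O(1)}X^{-1/m}$.

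For odd $m$ we apply this to each term of $\sum_{e\mid N}\mu(e)d_{N/e}$, replacing $X$ by $X/e$ and requiring the discriminant to be prime to $e$. The terms $e>z$ are negligible because $\kappa\ge2$. In both cases we obtain
$$\sum_N\mu^2(N)\Phi(N/X)d_N^{\rm new}=\dim\rho_\lambda\;v_m\beta\,(\iota X)^\kappa\tilde\Phi(\kappa)\big(1+O(X^{O(\delta)}z^{-1/2})\big).$$

Together with (2.1) and §5.2, this bounds the sum in Theorem A by $X^{1+O(\delta)-\eta/2}$. This proves the estimate in Theorem A. The dependence on $u$ is treated in §8.

## 6. The Euler product

From now on, omitting $u$ means averaging over it. Thus $D_k(w)=\prod_\ell D_{k,\ell}(w)$.

Choose a Haar random quadratic form $Q$ on $\mathbb Z_\ell^m$. On a fixed $j$-dimensional subspace of $\mathbb F_\ell^m$, choose a random bilinear form $B_j$ with $B_j(x,x)=Q(x)$. Let $\pi_j$ be the probability that $B_j$ is nondegenerate and $\ell^2\nmid N$.

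Suppose that $A=A_1\oplus0$ has rank $k-j$. Then $y^2\det B$ is congruent modulo $\ell$ to a unit square times the determinant of the lower right $j\times j$ block of $B$. By Lemma 3.1, with $t=q^{2w}$,
$$D_{k,\ell}(w)=\frac{q^{\binom k2}}{1-q}\sum_{\substack{0\le j\le k\\j\equiv m\ (2)}}\pi_j\,\ell^{\binom j2}\binom kj_\ell\phi_{(k-j)/2}(t).\tag{6.1}$$
The numbers $\pi_j$ do not depend on $k$. For even $m$ we also use (6.1) to define $D_{0,\ell}=\pi_0/(1-q)$.

**Proposition 6.1.** *We have*
$$E_\ell(t)=\frac{1-q}{(q;q)_m}(qt;q^2)_nD_{m,\ell}(w).$$
*Consequently, with $s=w+m/2$,*
$$Z_mD_m(w)=E(s)\prod_{j=1}^n\zeta(2w+2j-1).\tag{6.2}$$

*Proof.* We compute moments of fixed spaces in finite orthogonal groups by counting orbits, an idea going back to Rudvalis and Shinoda.

*Step 1: reduction to finite groups.* Let $\bar Q$ be the reduction of $Q$ modulo $\ell$. A Jordan splitting shows that the probability of $\ell^2\nmid N$, given $\bar Q$, is:

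- $1$ if $\ell\nmid N$ (type 0);
- $1-q$ if $\bar Q=Q_0\perp\langle0\rangle$, where $Q_0$ has nondegenerate polar form (type 1);
- $0$ otherwise.

Call this probability $\varpi(\bar Q)$. Type 1 does not occur when $\ell=2$ and $m$ is even. Each type that occurs has two isometry classes, except that type 0 has one class when $\ell=2$ and $m$ is odd.

Let $\mathcal R$ be the radical of the polar form, and let $d\le1$ be its dimension. Embed $\mathbb F_\ell^m$ as $\mathcal R^\perp$ in a nondegenerate quadratic space $\tilde V$ of dimension $m+d$. By Wall's theorem, the pairs $(V',B_j)$ with $V'\subset\mathbb F_\ell^m$ and $B_j$ nondegenerate correspond to the elements of the pointwise stabilizer $\mathcal G$ of $\mathcal R$ in $O(\tilde V)$. Let $\mathcal G^*$ be the half of $\mathcal G$ on which $j\equiv m\pmod 2$. Then (6.1) becomes
$$\frac{1-q}{(q;q)_m}D_{m,\ell}(w)=\sum_{[\bar Q]}\frac{\varpi(\bar Q)\,|\mathcal G^*|}{|\operatorname{Aut}\bar Q|}\ \mathbb E_{\mathcal G^*}\,\phi_{(m-j)/2}(t).$$

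The restriction map $\mathcal G\to\operatorname{Aut}\bar Q$ is bijective if $d=0$. For type 0 with $d=1$, it is onto with kernel of order $2$. For type 1, it is injective with image of index $\ell-1$. So the classes of each type have equal weights. These weights total $1$ for type 0 and $q$ for type 1.

*Step 2: moments.* Put $x=\ell^{m-j}$, and average over $\mathcal G^*$ and over the classes of one type. We claim that
$$\mathbb E\prod_{a=0}^{i-1}(x-\ell^a)=\ell^{i(i+1)/2}\qquad(0\le i\le n),\tag{6.3}$$
except that the value is smaller by $q^n$ for type 1 with $i=n$.

The product in (6.3), multiplied by $\ell^{di}$, counts fixed $i$-tuples in $\tilde V$ that are independent modulo $\mathcal R$. By Witt's theorem, the $\mathcal G$-orbits of such tuples correspond to the quadratic forms on $\mathcal U=\mathcal R\oplus\mathbb F_\ell^i$ that extend $\bar Q|_{\mathcal R}$ and embed in $\tilde V$. There are $\ell^{di+i(i+1)/2}$ extensions in all.

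If $\mathcal U^\perp$ contains a nonsingular vector, the stabilizer contains a reflection, and the orbit contributes $1$ to the mean over $\mathcal G^*$. Otherwise all Wall forms in the stabilizer are alternating, and the orbit contributes $1+(-1)^m$. There are three cases.

1. If $2\dim\mathcal U<\dim\tilde V$, every form embeds and contributes $1$. This covers all $i<n$, and also $i=n$ with $m$ odd and $d=0$.
2. If $2\dim\mathcal U=\dim\tilde V$, every nonzero form embeds and contributes $1$. For even $m$ we have type 0, and the zero form contributes $2$ for one class and $0$ for the other. For odd $m$ the zero form occurs only in type 1, and contributes $0$.
3. If $2\dim\mathcal U=\dim\tilde V+1$, then $m$ is even, $\ell$ is odd and the type is 1. Forms of rank at least $2$ embed and contribute $1$. A form of rank $1$ embeds for exactly one of the two classes, and then contributes $2$. The zero form does not embed.

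This proves the claim.

*Step 3: summation.* Let $\mathcal L$ be the linear functional on polynomials defined by the right side of (6.3) for all $i$. Checking on a basis gives $\mathcal L((x-1)f(x))=\ell\,\mathcal L(f(\ell x))$. Put
$$P_i=\prod_{a=0}^{i-1}(x-\ell^{2a}),\qquad \tilde P_i=\prod_{a=0}^{i-1}(x-\ell^{2a+1}).$$
Then
$$\mathcal LP_{i+1}=\ell^{i+1}\mathcal L\tilde P_i,\qquad \mathcal L\tilde P_{i+1}+(\ell^{2i+1}-1)\mathcal L\tilde P_i=\ell^{i+1}\mathcal LP_i.$$
By induction, $\mathcal LP_i=\ell^i$ and $\mathcal L\tilde P_i=1$.

For $r\le n$, the $q$-Vandermonde identity [GR, (II.6)] reads
$$\phi_r(t)=\sum_{i=0}^nq^iP_i(\ell^{2r})\,b_i(t).$$
So the mean of $\phi$ is $\sum_{i\le n}b_i$ for type 0 and $\sum_{i\le n}b_i-q^{2n}b_n$ for type 1. Inserting the weights $1$ and $q$ completes the proof. ∎

**Lemma 6.2.** *The function $E(s)/\zeta(2s+2n+1-m)$ is an absolutely convergent Euler product in $\Re s>\frac14$. If $m$ is odd, then $E_\ell(\ell^{2n})=1+q-q^{n+1}$.*

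*Proof.* By [GR, (II.5)],
$$\sum_{i\ge0}b_i(t)=\frac{(q;q^2)_\infty}{(qt;q^2)_\infty}.$$
Suppose that $|t|\le\ell^{2n+\sigma}$ with $0\le\sigma<\frac12$. Then $(t;q^2)_i\ll\ell^{(n+1)(n+\sigma)}$ for all $i$. Completing the sum in the definition of $E_\ell$ gives
$$(1-q^{2n+1}t)E_\ell(t)=\frac{(1+q)(q;q^2)_\infty}{(q^{2n+3}t;q^2)_\infty}+O\big(q^{(n+1)(1-\sigma)}\big)=1+O(q^{2-2\sigma}).$$
This proves the first claim. At $t=\ell^{2n}$ the series terminates at $i=n$. We then have $(qt;q^2)_n\sum b_i=1$ and $(qt;q^2)_nb_n=q^{-n}$, which proves the second. ∎

**Lemma 6.3.** *Let $h=m-k=2g$ with $1\le g\le n$. Then*
$$E_\ell(q^{1-h})=\frac{(q^2;q^2)_{n-g}}{(q^2;q^2)_g}\cdot\frac{1-q}{(q;q)_k}\,D_{k,\ell}(\tfrac{h+1}2).$$

*Proof.* Use Proposition 6.1, and compare the coefficients of $\pi_j$ in (6.1). At $t=q^{1-h}$, the polynomial $(qt;q^2)_n\phi_{(m-j)/2}(t)$ vanishes if $j>k$. If $j=k-2r$, its value divided by $\phi_r(q^{h+1})$ is
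$$q^{-\binom h2-2hr}\,\frac{(q;q)_{2r+h}}{(q;q)_{2r}}\cdot\frac{(q^2;q^2)_{n-g}}{(q^2;q^2)_g}.$$
The lemma now follows from $\binom m2-\binom k2=kh+\binom h2$ and
$$\binom mj_\ell\Big/\binom kj_\ell=q^{-jh}\frac{(q;q)_m(q;q)_{2r}}{(q;q)_k(q;q)_{2r+h}}.\qquad\blacksquare$$

## 7. The real integral

Let $\pm\vartheta_1,\dots,\pm\vartheta_n$ be the eigenangles of $-\gamma\in SO(m)$, and put $x_j=2+2\cos\vartheta_j$. Then $\Delta=\iota\prod x_j$, and $\chi$ is a symmetric polynomial in the $x_j$. With respect to $\prod d\vartheta_j/\pi$ on $[0,\pi]^n$, Weyl's density is
$$\frac{\prod_{i<j}(x_i-x_j)^2}{2^{n-1}n!}\quad(m\text{ even}),\qquad\frac{\prod_{i<j}(x_i-x_j)^2\prod_j(4-x_j)}{2^nn!}\quad(m\text{ odd}).\tag{7.1}$$

**Lemma 7.1.** *With $s=w+m/2$,*
$$I_m(w)\prod_{j=1}^n\zeta(2w+2j-1)=\frac{\dim\rho_\lambda}{o_m}\,\iota^{s-1/2}\,\Gamma_\lambda(s)\prod_{j=1}^n\zeta(m+2-2j-2s).$$

*Proof.* This is a classical integral of Hua type. By Weyl's character formula and Andréief's identity, $I_m(w)$ is $(-1)^{|\lambda|}\iota^w$ times an $n\times n$ determinant, up to a constant depending only on $m$. With $b=w+i-1$, its $(i,j)$ entry is
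$$\frac1\pi\int_0^\pi x^b\cos\mu_j\vartheta\,d\vartheta=\frac{\Gamma(2b+1)}{\Gamma(b+1+\mu_j)\Gamma(b+1-\mu_j)}$$
for even $m$, and
$$\frac2\pi\int_0^\pi x^b\sin\mu_j\vartheta\,\sin\tfrac\vartheta2\,d\vartheta=\frac{2\mu_j\,\Gamma(2b+1)}{\Gamma(b+\frac32+\mu_j)\Gamma(b+\frac32-\mu_j)}$$
for odd $m$.

Extract the numerators, and extract $1/(\Gamma(s+\mu_j)\Gamma(s-\mu_j))$ from column $j$. Row $i$ becomes a monic polynomial of degree $n-i$ in $-\mu_j^2$. The Vandermonde determinant and Weyl's dimension formula give
$$I_m(w)=c_m(-1)^{|\lambda|}\dim\rho_\lambda\;\iota^w\prod_{j=1}^n\frac{\Gamma(2w+2j-1)}{\Gamma(s+\mu_j)\Gamma(s-\mu_j)}.$$
Taking $w=0$ and $\lambda=0$ shows that $c_m=\prod_j\Gamma(m-j)\Gamma(j)/\Gamma(2j-1)$.

Put $\sigma=2w+2j-1$. The functional equation of $\zeta$ and the reflection formula give
$$\frac{\Gamma(\sigma)\zeta(\sigma)}{\Gamma(s-\mu_j)}=(-1)^{\lambda_j}(2\pi)^{\sigma-1}\Gamma(1-s+\mu_j)\zeta(1-\sigma).$$
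It remains to check that $o_mc_m=\iota^n(2\pi)^{n(m-n)}$. This holds for $m=1,2$. It follows in general from $o_{m+2}/o_m=2(2\pi)^{m+1}/m!$ and $c_{m+2}/c_m=\iota\,m!/2$. ∎

Let $J_h(w)=\int_{SO(h)}\det(1-\gamma)^wd\gamma$. By the gamma formula just proved, $J_{2g}$ has a pole of exact order $g$ at $w_0=\frac12-g$.

**Lemma 7.2.** *If $h=2g\ge2$ and $k=m-h\ge1$, then $I_m(w)/J_h(w)\to\frac12I_k(\frac{h+1}2)$ as $w\to w_0$.*

*Proof.* On polynomials, the functional $f\mapsto\int x^wf(x)\,d\vartheta/\pi$ has a simple pole at $w_0$. Its residue $\mathfrak r$ vanishes on multiples of $x^g$. So $\mathfrak r^{\otimes i}$ kills every monomial of degree greater than $i(g-1)$.

Expand each of the $n$ integrations in $I_m$ in a Laurent series. The squared Vandermonde product in $i$ variables is homogeneous of degree $i(i-1)$. Hence all terms with more than $g$ residues vanish. In a term with exactly $g$ residues, we may set those $g$ variables equal to zero in every factor other than their own Vandermonde product.

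This replaces $\chi$ by $\chi(\gamma\oplus1_h)$. It also produces the factor $\Delta^h$ in the remaining variables; for odd $m$ this includes the factor $4^g$ from (7.1). The remaining integral converges and has exponent $w_0+h=(h+1)/2$. The $g$ residues give the leading coefficient of $J_h$. Finally, the $\binom ng$ choices of variables and the constants in (7.1) for $m$, $h$ and $k$ combine to $\frac12$ in both parities. ∎

## 8. Completion of the proofs

**Proposition 8.1.** *If $h=m-k\ge2$ is even and $k\ge1$, then $\mathcal Z_m$ has at most a simple pole at $w_0=(1-h)/2$, and*
$$\operatorname*{Res}_{w=w_0}\mathcal Z_m(w)=-v_h\,\mathcal Z_k(\tfrac{h+1}2).$$

*Proof.* Write $h=2g$. The point $w_0$ corresponds to $s=(k+1)/2\ge1$, where the product $E(s)$ converges. Lemma 6.3 gives
$$E(\tfrac{k+1}2)\prod_{j=g+1}^n\zeta(2w_0+2j-1)=\zeta(2)\zeta(4)\cdots\zeta(h)\;Z_kD_k(\tfrac{h+1}2).$$
Lemma 7.1, applied in rank $h$ with $\lambda=0$, shows that $J_h(w)\prod_{j\le g}\zeta(2w+2j-1)$ has a simple pole at $w_0$, with residue
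$$-\frac{\zeta(3)\zeta(5)\cdots\zeta(h-1)}{2o_h}.$$
Multiply these two formulas, and use (6.2) and Lemma 7.2. The residue of $\mathcal Z_m$ is $-\frac{Z_h}{4o_h}\mathcal Z_k(\frac{h+1}2)$, as claimed. ∎

**The constant $c$.** We claim that $c=1/(Z_m\beta)$. Note that $\Gamma_\lambda(\frac12)=1$.

For even $m$, Lemma 6.3 with $k=0$ gives $E(\frac12)=\beta\,\zeta(2)\zeta(4)\cdots\zeta(m)$. The product $\prod_j\zeta(m+2-2j-2s)$ has residue $-\frac12\zeta(3)\cdots\zeta(m-1)$ at $\frac12$. So $\mathcal M/c$ has residue $-\frac12Z_m\beta$.

For odd $m$, count the forms of types 0 and 1 using the orders of the finite orthogonal groups. This gives
$$\mathbb P(\ell\nmid N)=(q;q^2)_{n+1},\qquad\mathbb P(\ell\,\|\,N)=q\,(q;q^2)_{n+1}.$$
Thus $\beta_\ell=(q;q^2)_{n+1}(1+q-q^{n+1})$. By Lemma 6.2, $\mathcal M/c$ has residue
$$\tfrac12\,\zeta(2)\zeta(4)\cdots\zeta(2n)\prod_\ell(1-q)(1+q-q^{n+1})=\tfrac12Z_m\beta.$$
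This proves the claim in both cases.

**Proof of Theorem B.** We may assume $\delta<\frac13$. By Huxley's prime number theorem in short intervals, for each fixed modulus, the $u_p$ with $p\in[P,P+H]$ equidistribute in $\hat{\mathbb Z}^\times$. There are $\gg X^{1-\delta}/\log X$ such primes. By the estimate in Theorem A, the mean of $G(p,X)$ therefore tends to $\int M_\Phi(\xi;u)\,du$.

Insert (6.2) and Lemma 7.1 into (3.2) and (3.4). Since $4v_mo_m=Z_m$ and $c=1/(Z_m\beta)$, the term $k=m$ equals
$$\frac1{2\pi i}\int_{(m/2+1)}\mathcal I(s)\,ds.$$
The integrand decays rapidly in vertical strips, so we may move the contour to $\Re s=\frac34$.

Put $x=m/2+1-j-s$. The factor $\Gamma(x+\lambda_j)\zeta(2x)$ of $\mathcal M$ has a pole at $x=\frac12$, and a pole at $x=0$ if $\lambda_j=0$. The trivial zeros of $\zeta$ cancel all its other poles.

The poles of the first kind that we cross are $s=(k+1)/2$, with $1\le k<m$ and $k\equiv m\pmod2$. By Proposition 8.1, their residues cancel the terms $\tau_k$ in (3.4). The poles of the second kind give the residues in the theorem. ∎

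**Proof of Corollary C.** For small $\xi$ the term $\tau_m$ vanishes, and the other terms of (3.4) are multiples of $\xi^{k/2}$ with $k\ge1$. For large $\xi$, move the contour in Theorem B to $\Re s=\frac14+\epsilon$, using Lemma 6.2. The only pole crossed is $s=\frac12$, where $\mathcal I$ has residue $(-1)^{m+1}/2$. ∎

**The dependence on $u$ in Theorem A.** We saw in §3 that only the square class of $u$ matters. If $m$ is odd, then every $k$ is odd. Scaling $(B,U,S'')$ by a unit $a$ preserves $y$ and the valuation of $N$, and multiplies $\det B$ by $a^k$. So the local densities do not depend on $u$.

Now let $m$ be even. Suppose that $u$ and $u'$ differ only by a nonsquare at an odd prime $\ell$, and that $M_\Phi(\cdot\,;u)=M_\Phi(\cdot\,;u')$. Taking $\xi$ small shows that the terms with $k<m$ agree. Hence the terms $\tau_m$ agree, and Mellin inversion gives $D_m(w;u)=D_m(w;u')$.

All local factors are positive for real $w>0$. To see this, take $B$ to be a direct sum of blocks $\left(\begin{smallmatrix}1&x\\0&a\end{smallmatrix}\right)$ with $a$ a unit, where $x=0$ at odd primes and $x=1$ at $2$. These realize every unit determinant with unit discriminant. It follows that the two factors at $\ell$ agree.

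As in (6.1), each of these factors is a linear combination of $\phi_0,\dots,\phi_n$. Only $\phi_n$ has a pole at $t=q^{1-m}$. It comes from the matrices $A$ of rank $m$, for which $y^2\det B$ is always a unit square. So its coefficient is positive when $u$ is a square at $\ell$, and zero otherwise. This contradiction completes the proof. ∎
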